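\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{cite}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}[proposition]{Lemma}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\e}{\mathsf{e}}
\newcommand{\eps}{\varepsilon}
\newcommand{\del}{\partial}
\newcommand{\av}[1]{\langle #1 \rangle}

\begin{document}

\title{Infinite surface stiffness in the critical three-dimensional XY model with a Gaussian boundary layer}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the XY model on a three-dimensional half-space, coupled to a sufficiently stiff massless Gaussian field on its boundary. We prove that the surface stiffness diverges as the bulk critical point is approached, and that at this point the surface correlations decay more slowly than any power. This establishes, for surfaces without vortices, two predictions of Metlitski's extraordinary-log scenario.
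\end{abstract}

\section{Introduction}

A critical system can end on a surface in several inequivalent ways \cite{Diehl}. If the surface couplings are strong, the surface orders before the bulk does, and the subsequent bulk transition is called extraordinary. The three-dimensional XY model is a borderline case. While the bulk is disordered, a strongly coupled surface has only quasi-long-range order, with correlations that decay as a power. What happens to this power at the bulk critical point $\beta_c$? Metlitski \cite{Metlitski} pointed out that this question was unsettled, and answered it by a renormalization group argument. His predictions include the following:
\begin{itemize}
\item The stiffness of the surface diverges as $\beta \uparrow \beta_c$, so that the decay exponent tends to zero.
\item At $\beta_c$, the surface correlations decay more slowly than any power.
\item More precisely, they behave as $(\log |x|)^{-q}$ with a universal $q>0$.
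\end{itemize}
This ``extraordinary-log'' behavior is supported by simulations \cite{HuDengLv,ToldinMetlitski}, and is also predicted for plane defects \cite{KrishnanMetlitski}.

Here we prove the first two statements for a surface without vortices. Let $\Lambda \subset \Z^2$ be a square. We consider angles $\theta_u$ on $\Lambda \times \{1,\dots,H\}$, a real field $\phi$ on $\Lambda$, fixed to zero at one site, and the weight $e^{-\mathcal S}$ with
\begin{equation}
\label{eq:action}
 \mathcal S = \frac K2 \sum_{x \sim y} (\phi_x-\phi_y)^2 - \beta_1 \sum_x \cos(\phi_x - \theta_{(x,1)}) - \beta \sum_{u \sim v} \cos(\theta_u-\theta_v).
\end{equation}
The bulk is thus the standard nearest-neighbor XY model, and the boundary has a kinetic term of its own. This is a lattice version of the action on which the analysis of \cite{Metlitski} is based (eq.~(2.3) there, for $N=2$), with the boundary spin $e^{i\phi}$ free of vortices. The quantities of interest are the infinite-volume limits
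\[
 g(x) = \av{\cos(\phi_0-\phi_x)}, \qquad V(x) = \av{(\phi_0-\phi_x)^2}.
\]
For $\beta_1=0$ one has $V(x) \sim (\pi K)^{-1} \log |x|$, so we regard $\log|x| / (\pi V(x))$ as the stiffness at distance $|x|$.

The rigorous study of the semi-infinite XY model goes back to Fr\"ohlich and Pfister \cite{FP}; for recent results on the semi-infinite Ising model, see \cite{GLMX}. By discarding the bulk, one obtains a power-law lower bound on the surface correlations: from \cite{FS,Ginibre} for a strongly coupled XY surface, and $g(x) \geq c|x|^{-1/(2\pi K)}$ for \eqref{eq:action}. We are not aware of a rigorous lower bound at $\beta_c$ that is better than a power, for either model. We show that for large $K$ and any $\beta_1>0$,
\begin{equation}
\label{eq:main}
 g(x) \geq \exp\Big( - C \frac{\log|x|}{\log\log|x|} \Big) \qquad \text{at } \beta = \beta_c .
\end{equation}
No unproven property of the critical bulk is assumed. We do not obtain the logarithmic law in the third statement, and we do not treat surface vortices.

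The idea is to use the third dimension to attach many disjoint pieces of critical bulk to the same surface. Each piece is much thicker than all previous ones, and reaches the surface through sparse legs. The legs transmit very little, but the coupling is relevant, so each piece still adds a fixed amount of stiffness. To make the contributions add up, we use a subadditive quantity on finite boxes, as in the homogenization of gradient fields \cite{AW}. Correlation inequalities take the place of the convexity that is available there.

Section~\ref{sec:ineq} collects these inequalities, and Section~\ref{sec:free} extracts the information we need on the critical bulk. In Section~\ref{sec:trees} we estimate the response of one piece of bulk. The main results are stated and proved in Section~\ref{sec:stiffness}. In Section~\ref{sec:relation} we compare them with the predictions.

\subsection*{Notation and conventions}

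All boundary conditions are free. The critical point $\beta_c \in (0,\infty)$ is the supremum of the $\beta$ for which the XY model on $\Z^3$ has finite susceptibility. For lattice points, $|x|$ is the maximum norm and $|x|_1$ the $\ell^1$ norm. A \emph{flow} $J$ is a real function on the edges of $\Z^2$, oriented in the coordinate directions, and $|J|$ is its $\ell^2$ norm. We write $\eta(J)=\sum_e \eta_e J_e$. The divergence is defined by $(\nabla\phi)(J) = \sum_x \phi_x \operatorname{div} J(x)$. The flow $\e$ equals $1$ on edges in the first (``horizontal'') direction and $0$ on the others. The constants $c,C>0$ may change from line to line.

\section{Correlation inequalities}
\label{sec:ineq}

By a \emph{ferromagnet} we mean a probability measure on $\R^m \times \T^n$ with density proportional to
\[
 \exp\Big( -\tfrac12 \Gamma(\xi) + \sum_u \lambda_u \cos u(\xi) \Big).
\]
Here $\Gamma$ is a positive definite quadratic form in the real variables, and $\lambda_u \geq 0$. Each $u$ is a real linear functional of the real variables plus an integer combination of the angles. For any $u$ of this kind, put $f(u) = \av{\cos u}$. To \emph{weaken} a ferromagnet is to decrease $\Gamma$ or some of the $\lambda_u$. We allow limits. Hence dropping a linear constraint, splitting a rotor into two, and increasing the covariance of the Gaussian variables are all weakenings.

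Let $Z(\omega)$ be the partition function with $\cos u$ replaced by $\cos(u+\omega_u)$. We call $\omega$ a \emph{twist}. The expansion $e^{\lambda \cos u} = \sum_q I_q(\lambda) e^{iqu}$ defines a probability distribution of integer \emph{currents} $q_u$, with expectation $\E$, such that $Z(\omega)/Z(0) = \E \cos (q \cdot \omega)$. In particular,
\begin{equation}
\label{eq:Pi}
 \Pi(\omega) := -\del_t^2 \log Z(t\omega)\big|_{t=0} = \E (q\cdot\omega)^2, \qquad \E\, q_u q_{u'} = -\lambda_u \lambda_{u'} \av{\sin u \sin u'}
\end{equation}
for $u \neq u'$.

Part (a) of the next lemma is due to \cite{Ginibre,FPark,MMP}. Part (b) is the analogue of the inequality of Regev and Stephens-Davidowitz \cite{RSD} for Gaussians on lattices, which was applied to the Villain model in \cite{AHPS}. We include the short proof.

\begin{lemma}
\label{lem:Ginibre}
Let $l$, $l'$ be linear functionals of the real variables.
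\begin{itemize}
\item[(a)] Weakening decreases $f(u)$ and increases $\av{l^2}$. It also decreases $\Pi(\omega)$, provided the twisted couplings are left unchanged.
\item[(b)] $f(u+u')f(u-u') \geq f(u)^2 f(u')^2$, and the same holds for the function $\omega \mapsto Z(\omega)/Z(0)$.
\item[(c)] $f(l) \geq e^{-\av{l^2}/2}$ and $\del_t^2 \log f(l'+tl) \geq -\av{l^2}$. Moreover, $\av{e^{l}}$ is at most its value for $\lambda=0$.
\end{itemize}
\end{lemma}

\begin{proof}
Take two copies $\xi = \xi_++\xi_-$ and $\xi' = \xi_+-\xi_-$, with twists $\omega$ and $\omega'$. Then $\Gamma(\xi)+\Gamma(\xi') = 2\Gamma(\xi_+)+2\Gamma(\xi_-)$, and the two cosines belonging to $u$ add up to
\[
 2 \cos\big(u(\xi_+) + \tfrac12(\omega_u+\omega'_u)\big) \cos\big(u(\xi_-) + \tfrac12(\omega_u-\omega'_u)\big).
\]
After expanding the exponential, the product weight has the form
\[
 \sum_i F_i(\xi_+,\omega+\omega') F_i(\xi_-,\omega-\omega')
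\]
with real $F_i$. For $\omega'=0$, every real product $F(\xi_+)F(\xi_-)$ therefore has non-negative expectation. Both $\cos u(\xi') - \cos u(\xi)$ and $l(\xi)^2 - l(\xi')^2$ are such products. It follows that $Z(\omega)/Z(0)$ decreases when $\Gamma$ or an untwisted coupling increases, which gives the claim on $\Pi$. Products of two such differences, at $\omega=0$, give the rest of (a).

We also read off that $Z(\omega)Z(\omega') = \sum_i a_i(\omega+\omega')a_i(\omega-\omega')$ with real $a_i$. There is a formula of the same type for $f(u)f(u')$. So (b) is the Cauchy--Schwarz inequality. Iterating $f(2l) \geq f(l)^4$ gives the first claim in (c), and expanding (b) to second order gives the second. For the last one, shift the Gaussian variables and use $Z(\omega) \leq Z(0)$.
\end{proof}

By (a), the limits defining $g$ and $V$ exist.

An \emph{XY network} is a ferromagnet with only pair interactions $\lambda_{ab}\cos(\theta_a-\theta_b)$. Its two-point function is $G(a,b) = \av{\cos(\theta_a-\theta_b)}$. We also admit Villain edges, across which the angle difference has a wrapped Gaussian weight. These are limits of chains of XY edges \cite{AHPS}, so that the inequalities below extend to them. The \emph{transmission} of a network with two terminals is the two-point function of the terminals. Transmissions multiply when networks are put in series.

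Let $c_A$ and $s_B$ denote monomials in the $\cos\theta_a$ and in the $\sin\theta_a$. In the presence of non-negative fields coupled to the $\cos\theta_a$, one has \cite{Monroe,Dunlop}
\begin{equation}
\label{eq:Monroe}
 \av{c_A c_B} \geq \av{c_A}\av{c_B}, \qquad 0 \leq \av{c_A s_B} \leq \av{c_A}\av{s_B}.
\end{equation}
We note three consequences. First, fixing $\theta_b=0$ gives
\begin{equation}
\label{eq:chain}
 G(a,c) \geq G(a,b)G(b,c).
\end{equation}
Second, with $u = \theta_a-\theta_b$ and $u'=\theta_c-\theta_d$,
\begin{equation}
\label{eq:Lebowitz}
 |\av{\sin u \sin u'}|,\ \operatorname{Cov}(\cos u, \cos u') \ \leq\ \tfrac12 \big[ G(a,c)G(b,d) + G(a,d)G(b,c) \big].
\end{equation}
Indeed, put $m_1 = \av{c_ac_bs_cs_d}$, $m_2 = \av{c_ac_cs_bs_d}$ and $m_3 = \av{c_ac_ds_bs_c}$. By $O(2)$ invariance, $\av{\sin u\sin u'} = 2m_2-2m_3$ and $\av{\cos u\cos u'} = 4m_1+2m_2+2m_3$, and \eqref{eq:Monroe} applies to each $m_i$. Third, let an additional rotor $o$ be joined to some sites $a$ of a network by edges of strength $\lambda$, and twist these edges by $t_a$. Then
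\begin{equation}
\label{eq:ground}
 \Pi(t) \leq \frac{\lambda^2}{2} \sum_{\{a,a'\}} G(a,a') (t_a-t_{a'})^2,
\end{equation}
where $G$ refers to the network without $o$. To see this, fix $\theta_o=0$. The currents into $o$ sum to zero, so that \eqref{eq:Pi} gives $\Pi(t) = \lambda^2 \sum_{\{a,a'\}} \av{s_as_{a'}} (t_a-t_{a'})^2$. By \eqref{eq:Monroe}, $\av{s_as_{a'}}$ increases when the fields are switched off.

Finally, we need the Lieb--Rivasseau inequality \cite{Lieb,Rivasseau}. Divide the edges into two networks, and let $Y$ be the set of their common vertices. For $x$ in the first network and $z$ in the second,
\begin{equation}
\label{eq:LR}
 G(x,z) \leq \sum_{y \in Y} G_1(x,y) G(y,z),
\end{equation}
where $G_1$ is the two-point function of the first network alone.

\section{The free surface}
\label{sec:free}

For the XY model on the cube $[-L,L]^3$, let $\Phi_\beta(L)$ be the sum of $G(0,y)$ over the boundary sites $y$. If $\Phi_\beta(L)<1$, then \eqref{eq:LR} gives
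\begin{equation}
\label{eq:expdecay}
 G(0,x) \leq \Phi_\beta(L)^{\lfloor |x|/L \rfloor} \qquad \text{on } \Z^3 .
\end{equation}
Hence correlations decay exponentially for $\beta<\beta_c$. By continuity in $\beta$, it also follows that $\Phi_{\beta_c}(L) \geq 1$ for all $L$. So at $\beta_c$ there is a site $y$ on the bottom face of the cube with $G(0,y) \geq cL^{-2}$. By \eqref{eq:chain}, its mirror image $y'$ on the top face fulfills
\begin{equation}
\label{eq:leg}
 G(y,y') \geq cL^{-4}.
\end{equation}

We now turn to the XY model on the half-space, without boundary layer. For $x \in \Z^2$, let $G(x)$ be the two-point function of the surface sites $(0,1)$ and $(x,1)$. We fix
\[
 p = 7/2 .
\]
The next lemma provides a scale $s$ at which $G$ touches a power law that bounds it everywhere.

\begin{lemma}
\label{lem:scale}
For each large $L$ there are $\beta'<\beta_c$, $A \geq L^{1/5}$ and $s \in [L^{1/13},L^2]$ such that, at $\beta'$,
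\[
 G(x) \leq A|x|^{-p} \quad (x \neq 0), \qquad G(x) \geq As^{-p} \quad (|x|_1 \leq s).
\]
The lower bound still holds, up to a factor $\frac12$, in any box $\Lambda\times\{1,\dots,H\}$, provided the two sites are at distance at least $L^2$ from its top and its sides.
\end{lemma}

\begin{proof}
Choose $\beta' \in (\beta_c/2,\beta_c)$ with $\Phi_{\beta'}(L) = \frac12$. The infrared bound \cite{FSS} gives $G(u,v) \leq C/|u-v|$ on $\Z^3$, cf.\ \cite{Sokal}, and hence also on the half-space. The Messager--Miracle-Sol\'e inequality \cite{MMS,vEL1}, for planes perpendicular to the surface, shows that $G(d e_1)$ decreases in $d$ and that
\begin{equation}
\label{eq:MMS}
 G(|x|_1 e_1) \leq G(x) \leq G(|x| e_1).
\end{equation}

Let $z$ be the site at distance $L$ above the origin of the surface. Comparison with the cube around $z$ shows that $\sum G(z,y) \geq \frac1{12}$, the sum being over surface sites with $|y| \leq L$. Each term is at most $C/L$, so the sites with $|y| \leq c\sqrt L$ contribute at most $\frac1{24}$. Hence there is a $y$ with $d = |y| \in [c\sqrt L, L]$ and $G(z,y) \geq c/(d^2\log L)$. We may assume that its first coordinate is $d$. Reflection positivity in the plane $x_1 = d/2$ gives
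\[
 G(z,y)^2 \leq G(z,z+de_1)\, G(de_1) \leq C d^{-1} G(de_1).
\]
Thus $d^p G(de_1) \geq cL^{1/4}(\log L)^{-2} \geq L^{1/5}$.

Let $A$ be the maximum of $d^pG(de_1)$ over all $d \geq 1$, attained at $s$. The infrared bound gives $A \leq Cs^{5/2}$, so $s \geq L^{1/13}$, and \eqref{eq:expdecay} gives $s \leq L^2$. The two bounds on $G$ follow from \eqref{eq:MMS}. Finally, switch off the couplings between the box and the rest of the half-space. By \eqref{eq:Lebowitz} and \eqref{eq:expdecay}, this changes the two-point function by at most $L^C2^{-L}$, whereas $As^{-p} \geq L^{-7}$.
\end{proof}

\section{Trees}
\label{sec:trees}

In this section, the boundary layer is replaced by a family of trees. We set
\[
 k = 2^{11}, \qquad b = 2k, \qquad \ell_j = \ell_0 b^j ,
\]
with an integer $\ell_0$. A square of \emph{level} $j$ has side $\ell_j$. If $j \geq 1$ and its lower left corner is $z$, it has $k^2$ \emph{children} of level $j-1$, with corners $z + 2\ell_{j-1}(i_1,i_2)$, $0 \leq i_1,i_2<k$. The children thus cover a quarter of their parent. We start from $R^2$ \emph{roots} of level $n$, with corners $2\ell_n(i_1,i_2)$, $0 \leq i_1,i_2<R$. They lie in a square $\Lambda'$ of side $2\ell_nR$. In each descendant of level $0$, one site is marked.

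Let $L,\beta',A,s$ be as in Lemma~\ref{lem:scale}, and assume
\begin{equation}
\label{eq:geometry}
 2\ell_n \leq s < 2\ell_{n+1}, \qquad \ell_n R \geq L^3 .
\end{equation}
The \emph{tree network} consists of the following parts.
\begin{itemize}
\item An XY box over $\Lambda'$, at inverse temperature $\beta'$ and of height larger than $L^2$.
\item One rotor for each square. A square $a$ that is not a root is joined to its parent by a Villain edge of variance $\frac15$, followed by an XY edge of strength $4$. The current through this connection is $Q_a$. Its transmission $\rho = e^{-1/10} I_1(4)/I_0(4)$ fulfills $\rho^2>\frac12$.
\item For each square of level $0$, a network of transmission $\tau>0$ that joins its rotor to the marked site on the surface of the box.
\end{itemize}
The coupling between neighboring squares of level $j$ is measured by
\[
 \eps_j = \tau^2 A \rho^{2j} k^{4j} \ell_j^{-p}.
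\]
By our choice of $k$, we have $\eps_{j+1} = 4\rho^2\eps_j \geq 2\eps_j$. This expresses that the coupling is relevant.

\begin{lemma}
\label{lem:trees}
There are absolute constants $\eps \in (0,1)$ and $c>0$ with the following property. Let $L$ and $n$ be large and $\eps_n=\eps$. Suppose that $|t_a| \leq b^{j+1-n}$ for all $a$ of level $j<n$, and that each root has two children $a^\pm$ with $t_{a^+}-t_{a^-} \geq \frac12$. Then
\[
 \E \Big( \sum_a t_a Q_a \Big)^2 \geq c R^2 .
\]
\end{lemma}

\begin{proof}
Let $\kappa_j(a,a')$ be the two-point function of two squares of level $j$, after all rotors of higher level have been deleted together with their connections.

\emph{Upper bound on $\kappa_j$.} For $a \neq a'$ put
\[
 U_j(a,a') = \tau^2\rho^{2j} A \sum_{y \in a,\ y' \in a'} |y-y'|^{-p},
\]
where $y,y'$ are marked sites. The corners of the squares of level $j$ lie in $2\ell_j\Z^2$. So $U_j(a,a')$ is comparable to $\eps_j \|a-a'\|^{-p}$, with $\|a-a'\|$ the distance of the corners in units of $\ell_j$. As $p>2$,
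\[
 \sum_{a' \neq a} U_j(a,a') \leq C\eps_j, \qquad \sum_{a'' \neq a,a'} U_j(a,a'')U_j(a'',a') \leq C\eps_j U_j(a,a').
\]
Let $\gamma_j$ be the maximum of $\kappa_j/U_j$. Lemma~\ref{lem:scale} gives $\gamma_0 \leq 1$.

Let $\alpha \neq \alpha'$ have level $j+1$. We regard each rotor of level $j+1$ as $k^2$ copies, one for each child, glued together by infinite couplings. Apply \eqref{eq:LR} with the gluing of $\alpha$ as the second network. This gives $\kappa_{j+1}(\alpha,\alpha') \leq \rho\sum_a G'(a,\alpha')$, where $a$ runs over the children of $\alpha$ and $G'$ is computed without $\alpha$. Now apply \eqref{eq:LR} to $G'$, with all remaining gluings as the second network. We obtain
\[
 \kappa_{j+1}(\alpha,\alpha') \leq \sum_{\alpha'' \neq \alpha} \Big( \rho^2 \sum_{a \subset \alpha,\ a'' \subset \alpha''} \kappa_j(a,a'') \Big) \kappa_{j+1}(\alpha'',\alpha').
\]
The bracket is at most $\gamma_j U_{j+1}(\alpha,\alpha'')$, and $\kappa_{j+1}(\alpha',\alpha')=1$. Hence $\gamma_{j+1} \leq \gamma_j + C\eps_{j+1}\gamma_j\gamma_{j+1}$, that is, $\gamma_{j+1}^{-1} \geq \gamma_j^{-1} - C\eps_{j+1}$. Since $\sum_{j \leq n}\eps_j \leq 2\eps$, we conclude that for small $\eps$,
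\begin{equation}
\label{eq:upper}
 \kappa_j \leq 2U_j \qquad (j \leq n).
\end{equation}
Next, glue all rotors of level greater than $j$ into one. By Lemma~\ref{lem:Ginibre}(a), \eqref{eq:ground} and \eqref{eq:upper}, any real numbers $x_a$ fulfill
\begin{equation}
\label{eq:level}
 \E\Big( \sum_{a \text{ of level } j} x_aQ_a \Big)^2 \leq C\eps_j \sum_a x_a^2 .
\end{equation}
This remains true if some trees are detached or higher levels are deleted.

\emph{Lower bound on $\kappa_j$.} Let $\kappa_j^\circ(a,a')$ be defined as $\kappa_j(a,a')$, but with only the trees below $a$ and $a'$ attached to the box. To compute $\kappa^\circ_{j+1}(\alpha,\alpha')$, expand the normalized weights of the $2k^2$ connections to the children in Fourier series. All terms in the numerator and the denominator are non-negative. In the numerator, we keep those in which one unit of current passes through one child of $\alpha$ and one child of $\alpha'$. In the denominator, the term without currents equals $1$. So the reciprocal of the denominator is the probability that these $2k^2$ currents vanish, which is at least $1-C\eps_j$ by \eqref{eq:level}. Therefore
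\[
 \kappa^\circ_{j+1}(\alpha,\alpha') \geq (1-C\eps_j)\,\rho^2 \sum_{a \subset \alpha,\ a' \subset \alpha'} \kappa_j^\circ(a,a').
\]
Call a root \emph{inner} if it is at distance at least $L^2$ from the boundary of $\Lambda'$. By \eqref{eq:geometry}, at least half of the roots are inner. For such a root, iterate the last inequality and use Lemma~\ref{lem:scale} at level $0$. For all $j<n$, this gives
\begin{equation}
\label{eq:lower}
 \rho^{2(n-j)} \sum_{a \subset a^+,\ a' \subset a^-} \kappa_j^\circ(a,a') \geq \tfrac14 \tau^2\rho^{2n}k^{4(n-1)} A s^{-p} \geq c_1\eps ,
\end{equation}
with an absolute constant $c_1>0$.

\emph{The top levels.} Let $\mu$ be an integer, to be fixed below, and $j=n-\mu$. For a root $r$, let $P_r$ be the sum of $t_aQ_a$ over its descendants of level at least $j$. Let $r$ be inner. By Lemma~\ref{lem:Ginibre}(a), detaching the other trees decreases $\E P_r^2$. In the resulting network, the probability that all currents in $P_r$ vanish is at least $\frac12$ by \eqref{eq:level}, if $\eps$ is small depending on $\mu$.

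Now take $a \subset a^+$ and $a' \subset a^-$ of level $j$. Consider the event that one unit of current flows from $a$ through $r$ to $a'$, and that all other currents in $P_r$ vanish. By the same Fourier expansion, its probability is at least $\frac12\rho^{2\mu}\kappa_j^\circ(a,a')$. On this event, $|P_r| \geq \frac12 - \frac{2}{b-1} \geq \frac14$. These events are disjoint, so \eqref{eq:lower} gives $\E P_r^2 \geq c_1\eps/32$.

We return to the full network. By \eqref{eq:chain} and \eqref{eq:upper}, two rotors in the top $\mu$ levels of different trees $r,r'$ have two-point function at most $2\rho^{-2\mu}U_n(r,r')$. Then \eqref{eq:Pi} and \eqref{eq:Lebowitz} give $|\E P_rP_{r'}| \leq C_\mu\eps^2\|r-r'\|^{-2p}$. Hence
\begin{equation}
\label{eq:top}
 \E\Big(\sum_r P_r\Big)^2 \geq \big( c_1\eps/64 - C_\mu\eps^2 \big) R^2 .
\end{equation}

\emph{The lower levels.} At level $i$ we have $\sum_a t_a^2 \leq CR^2 4^{i-n}$. By \eqref{eq:level}, the levels $i<n-\mu$ together contribute at most $C2^{-\mu}\sqrt\eps R$ to the $L^2$ norm of $\sum_a t_aQ_a$, with $C$ independent of $\mu$. In view of \eqref{eq:top}, it suffices to choose first $\mu$ large and then $\eps$ small.
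\end{proof}

\section{The surface stiffness}
\label{sec:stiffness}

We return to the model \eqref{eq:action}. Our main results are the following two propositions.

\begin{proposition}
\label{prop:critical}
There is an absolute constant $K_0$ such that for $K \geq K_0$, $\beta_1>0$, $\beta \geq \beta_c$ and all large $|x|$,
\[
 V(x) \leq C\frac{\log|x|}{\log\log|x|}, \qquad g(x) \geq \exp\Big( -C\frac{\log|x|}{\log\log|x|} \Big).
\]
In particular, $|x|^\delta g(x) \to \infty$ for every $\delta>0$.
\end{proposition}

\begin{proposition}
\label{prop:approach}
Let $K \geq K_0$ and $\beta_1>0$. For each $\beta<\beta_c$,
\[
 \liminf_{|x| \to \infty} \frac{V(x)}{\log|x|} > 0, \qquad \text{whereas} \qquad \lim_{\beta \uparrow \beta_c}\ \limsup_{|x| \to \infty} \frac{V(x)}{\log|x|} = 0 .
\]
\end{proposition}

Since $g \geq e^{-V/2}$ by Lemma~\ref{lem:Ginibre}(c), the decay exponent of $g$ also tends to zero as $\beta\uparrow\beta_c$.

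We first introduce the quantity that is iterated. A \emph{cell} $\square$ is the system \eqref{eq:action} on a square of side $h \geq 2$, with $H=h$. With $\eta=\nabla\phi$ and $\e$ restricted to the edges of the square, let
\[
 D(h) = \av{\eta(\e)^2}_\square \,/\, |\e|^2 .
\]
By Lemma~\ref{lem:Ginibre}(a), $\av{\eta(J)^2}_\square \leq |J|^2/K$ for all flows $J$, so $D(h) \leq 1/K$. Let $\bar J$ be obtained by averaging $J$ separately over the horizontal and the vertical edges of the cell. By the symmetries of the square,
\begin{equation}
\label{eq:symmetry}
 \av{\eta(\bar J)^2}_\square = D(h)|\bar J|^2, \qquad \av{\eta(\e)\eta(\bar J)}_\square = D(h)\, \e \cdot J .
\end{equation}

We also need flows that spread out a charge. Let $a \subset a'$ be squares of sides $\ell \leq \ell'$, with uniform probability distributions $\nu_1(x_1)\nu_2(x_2)$ and $\nu'_1(x_1)\nu'_2(x_2)$. Consider the flow whose values on the horizontal and the vertical edge leaving $x$ are
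\begin{equation}
\label{eq:flow}
 \nu_2(x_2) \sum_{t \leq x_1} (\nu_1'-\nu_1)(t), \qquad \nu_1'(x_1)\sum_{t \leq x_2}(\nu'_2-\nu_2)(t).
\end{equation}
It is supported in $a'$, and its divergence is the difference of the two distributions. It is bounded by $1/\ell$, and its horizontal part has $\ell^1$ norm at most $\ell'$. If both squares are unions of cells, each component varies by at most $h/\ell^2$ within a cell. Furthermore, a point mass in a square of side $\ell$ can be spread uniformly over that square by a flow with $|J|^2 \leq C\log\ell$.

In the setting of Section~\ref{sec:trees}, let $J^a$ be the flow \eqref{eq:flow} from $a$ to its parent. There is an absolute constant $C_0 \geq 1$ such that, for all real $x_a$,
\begin{equation}
\label{eq:Bessel}
 \Big| \sum_a x_aJ^a \Big|^2 \leq C_0 \sum_a x_a^2 .
\end{equation}
Indeed, for $i \leq j$ the flows of level $i$ are supported on a fraction $4^{i-j}$ of each square of level $j+1$. So the scalar product of the contributions of these two levels is at most $C2^{i-j}$ times the product of the norms of their coefficients. We set
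\[
 K_0 = 40\,C_0 .
\]

\begin{lemma}
\label{lem:step}
Let $K=K_0$, $\beta=\beta_c$ and $\beta_1>0$. For all large $h$ there is $h' \in [h^2,h^C]$ such that
\[
 D(h') \leq D(h) - cD(h)^2 + C(\log h)^{-1/22}.
\]
\end{lemma}

\begin{proof}
We abbreviate $D=D(h)$.

\emph{Geometry.} Let $\ell_0=3h$ and $L=h^{C_1}$, with a large integer $C_1$ fixed below. Take $\beta',A,s$ from Lemma~\ref{lem:scale}, and choose $n$ and the smallest $R$ that fulfill \eqref{eq:geometry}. Put $h'=2\ell_nR$. For $C_1$ large, $\ell_n \geq h^3$. Let $m$ be the largest integer with
\[
 M := k^{2m} \leq \sqrt{\log h}.
\]
Then $m<n$ and $4^{-m} \leq C(\log h)^{-1/22}$.

Tile $\Lambda'$ by squares of side $h$, and discard those contained in a square of level $n-m$. Let $B$ be the set of edges of $\Lambda'$ that do not lie inside one of the remaining tiles. In $\Lambda'$, and in each root, $B$ makes up a fraction at most $C(4^{-m}+h^{-1})$ of the edges. Of the couplings $\beta$ and $\beta_1$ in the system of side $h'$, we keep only the following.
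\begin{itemize}
\item Those of the cell over each remaining tile.
\item Those of the box $\Lambda' \times \{2h+2,\dots,h'\}$, reduced to $\beta'$.
\item Over each square of level $0$, a \emph{leg}. This is a cube of side $2h+1$. We attach it to $\phi$ by the single $\beta_1$-edge at the site $y$ of \eqref{eq:leg}, and to the box by a single edge of strength $\lambda \leq \beta_c$ at $y'$. The projection of $y$ is the marked site.
\end{itemize}
These parts are disjoint.

\emph{Weakening the boundary layer.} Regard $\eta=\nabla\phi$ as a family of edge variables, and drop the constraint that it be a gradient, except inside the cells. Without the legs, the cells are then independent, and the $\eta_e$, $e \in B$, are independent Gaussians of variance $1/K$. We couple a leg in the root $r$ to the angle
\[
 \psi_r + \eta(J^y) + \sum_a \eta(J^a).
\]
Here $\psi_r$ is a new free rotor, $J^y$ spreads the marked site $y$ over its square of level $0$, and $a$ runs over the squares containing $y$, other than $r$. This is a weakening. Indeed, we recover the previous system by restoring the constraint and by forcing, with infinite couplings, $\psi_r$ minus the mean of $\phi$ over $r$ to be independent of $r$.

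Next, we increase the covariance of the contributions of $B$. By \eqref{eq:Bessel} and the choice of $K_0$, we may replace the $B$-parts of $\eta(J^a)$, $\eta(J^y)$ and $\eta(\e)$ by independent Gaussians $\zeta_a$, $\zeta_y$ and $\zeta$. Their variances are $\frac1{10}$, $C\log h$ and $2|B|/K$. From now on, $\eta$ denotes the cell variables, extended by zero to $B$, and $X=\eta(\e)$. Lemma~\ref{lem:Ginibre}(a) gives
\begin{equation}
\label{eq:relaxed}
 h'(h'-1)D(h') \leq \av{X^2} + C h'^2 (4^{-m}+h^{-1}).
\end{equation}

The Villain edge $\zeta_y$ and the leg, with its two attaching edges, form a network with two terminals. Call its transmission $\tau$. For $\lambda=\beta_c$ we have $\tau \geq h^{-C}$ by \eqref{eq:leg}, with $C$ independent of $C_1$. As $A \geq L^{1/5}$, we can fix $C_1$ such that then $\eps_n \geq \eps_0 \geq 1$. We lower $\lambda$ until $\eps_n$ equals the constant $\eps$ of Lemma~\ref{lem:trees}.

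\emph{The decrease of the variance.} For $a$ of level less than $n-m$, the flow $J^a$ is supported in $B$. Hence the cells interact with the legs only through the angles
\[
 \Theta_\alpha = \psi_r + \sum_{\alpha \subseteq a \subsetneq r} \big( \eta(J^a)+\zeta_a \big),
\]
where $\alpha$ has level $n-m$. There are $M$ of them in each root. Integrating out the lower levels, the legs and the box yields a positive function of $\Theta$, with non-negative Fourier coefficients $W(Q)$.

For $Q \in \Z^M$ belonging to the root $r$, put $Q_a=\sum_{\alpha \subseteq a}Q_\alpha$ and $J(Q)=\sum_a Q_aJ^a$, where $a \subsetneq r$ has level at least $n-m$. Write $f(J) = \av{\cos\eta(J)}_\square$. Without the legs, the angles $\Theta^r$ of different roots are independent. Their densities $w_r$ have the Fourier coefficients
\[
 \hat w_r(Q) = \mathbf 1\Big\{\sum_\alpha Q_\alpha=0\Big\}\ e^{-\sum_a Q_a^2/20} \prod_{\square \subset r} f(J(Q)|_\square).
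\]
The currents $Q=(Q^r)_r$ have a distribution proportional to $W(Q)\prod_r\hat w_r(Q^r)$.

Inserting $e^{itX}$ into the partition function replaces $f(J|_\square)$ by $f((J+t\e)|_\square)$ in every cell. We differentiate twice at $t=0$. By Lemma~\ref{lem:Ginibre}(c), the second logarithmic derivative of each factor is at least $-Dh(h-1)$. Therefore
\begin{equation}
\label{eq:gain}
 \av{X^2} \leq h'(h'-1)D - \E\Big(\sum_r u_r(Q^r)\Big)^2,
\end{equation}
where
\[
 u_r(Q) = \sum_{\square\subset r} u(J(Q)|_\square), \qquad u(J) = \frac{\av{\eta(\e)\sin\eta(J)}_\square}{f(J)} .
\]

\emph{Linearization.} We claim that every flow $J$ on a cell fulfills
\begin{equation}
\label{eq:cell}
 |u(J) - D\,\e\cdot J| \leq Ch\big( |J|^3 + |J-\bar J| \big).
\end{equation}
For $|J| \leq 1$, Lemma~\ref{lem:Ginibre}(c) gives $f(J) \geq \frac12$ and Gaussian bounds on all moments. Hence $u(J) = \av{\eta(\e)\eta(J)}_\square + O(h|J|^3)$, and the claim follows from \eqref{eq:symmetry}. By the same lemma, $\log f(J) + |J|^2/2K$ is convex and lies between $0$ and $|J|^2/2K$. This implies $|u(J)| \leq Ch|J|$, which settles the case $|J|>1$.

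Let $\ell_nt_a$ be the sum of $J^a$ over the horizontal edges outside of $B$, and put
\[
 v_r(Q) = \ell_n^{-1}u_r(Q) - D\sum_{a \subsetneq r} t_aQ_a .
\]
Note that $t_a=0$ below level $n-m$. On each cell, $J=J(Q)$ fulfills $|J| \leq Ch|Q|_1/\ell_{n-m}$ and $|J-\bar J| \leq Ch^2|Q|_1/\ell_{n-m}^2$. Summing \eqref{eq:cell} over at most $\ell_n^2/h^2$ cells, and using $b^{2m} \leq \log h$, we find
\begin{equation}
\label{eq:v}
 |v_r(Q)| \leq Cb^{2m}h\,\ell_n^{-1}|Q|_1^3 \leq h^{-1}|Q|_1^3 .
\end{equation}

We have to exclude that these errors add up coherently over the roots. For this we use a duality between the covariances of angles and currents, of the kind studied in \cite{vEL2}. The function $v_r$ is odd. Define
\[
 \chi_r(\Theta^r) = w_r(\Theta^r)^{-1}\sum_Q \hat w_r(Q)v_r(Q)\sin(Q\cdot\Theta^r).
\]
Then $\int w_r\chi_r e^{iQ\cdot\Theta^r} = i\hat w_r(Q)v_r(Q)$, so that $\av{\chi_r\chi_{r'}} = -\E\, v_rv_{r'}$ for $r \neq r'$. Consequently,
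\[
 \E\Big(\sum_r v_r\Big)^2 + \Big\langle \Big(\sum_r\chi_r\Big)^2 \Big\rangle = \sum_r \big( \E v_r^2 + \av{\chi_r^2} \big).
\]
Each $\Theta_\alpha$ contains its own Gaussian $\zeta_\alpha$. Hence $w_r \geq c^M$ and $\hat w_r(Q) \leq \prod_\alpha e^{-Q_\alpha^2/20}$. Moreover, the probability that $Q^r=Q$ is at most $\hat w_r(Q)$. Indeed, integrating out everything else gives a positive function of $\Theta^r$, whose Fourier coefficients are non-negative and largest at zero. With \eqref{eq:v} and $M \leq \sqrt{\log h}$, we obtain
\begin{equation}
\label{eq:error}
 \E\Big(\sum_r v_r\Big)^2 \leq C^Mh^{-2}R^2 \leq h^{-1}R^2 .
\end{equation}

\emph{The linear part.} We have $\E(\sum_a t_aQ_a)^2 = \Pi(\omega)$, where $\omega$ twists the $\beta_1$-edge at the marked site $y$ by $\sum_{a \ni y}t_a$. By Lemma~\ref{lem:Ginibre}(a), this can only decrease under further weakening. We remove the bulk spins of the cells and drop the remaining gradient constraints. By \eqref{eq:Bessel}, we may then replace the $\eta(J^a)+\zeta_a$ by independent Gaussians of variance $\frac15$. After inserting XY edges of strength $4$, we arrive at the tree network.

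It remains to check the hypotheses of Lemma~\ref{lem:trees}. The $\ell^1$ bound on \eqref{eq:flow} gives $|t_a| \leq b^{j+1-n}$. The sum of $J^a$ over all horizontal edges is the horizontal displacement between the centers of $a$ and of its parent. So for a rightmost child $a^+$ and a leftmost child $a^-$ of a root,
\[
 t_{a^+}-t_{a^-} \geq 1 - k^{-1} - C(4^{-m}+h^{-1}) \geq \tfrac12 .
\]
Thus $\E(\sum_a t_aQ_a)^2 \geq cR^2$. With \eqref{eq:error} and $\ell_nR=h'/2$, it follows that
\[
 \E\Big(\sum_r u_r\Big)^2 \geq h'^2\big( cD^2 - Ch^{-1/2} \big).
\]
Inserting this into \eqref{eq:gain} and \eqref{eq:relaxed} proves the lemma.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:critical}]
By Lemma~\ref{lem:Ginibre}, it suffices to bound $V$ for $K=K_0$ and $\beta=\beta_c$. Iterating Lemma~\ref{lem:step} yields a sequence with $h_i^2 \leq h_{i+1} \leq h_i^C$, such that $D_i=D(h_i) \leq 1$ fulfills
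\[
 D_{i+1} \leq D_i - cD_i^2 + C2^{-i/22}.
\]
We may assume $c \leq \frac12$, so that $x-cx^2$ increases on $[0,1]$. By induction, $D_i \leq N/i$ for a sufficiently large constant $N$. Hence
\begin{equation}
\label{eq:D}
 D(h_i) \leq C/\log\log h_i .
\end{equation}

We claim that for any $\beta$, any $K \geq 1$ and $2 \leq h \leq |x|$,
\begin{equation}
\label{eq:VD}
 V(x) \leq C\log h + C\big( D(h)+h^{-1} \big)\log|x| .
\end{equation}
Tile the plane by cells. Spread a unit charge at $0$ over its cell, and then, by the flows \eqref{eq:flow}, successively over nested squares of side $2^ih$, until the side exceeds $|x|$. Do the same for $x$, and spread the last two squares over a common one of comparable size. This writes $\phi_0-\phi_x = \eta(J')+\eta(J)$, where $J'$ consists of the two initial steps and $|J'|^2 \leq C\log h$.

The $i$th step of $J$ is bounded by $C(2^ih)^{-1}$ on a square of side $C2^ih$. It follows that $|J|^2 \leq C\log|x|$, and that the edges between cells contribute at most $Ch^{-1}\log|x|$ to this. In the same way, $\sum_\square |J-\bar J|^2 \leq C$. Now weaken the system to independent cells and independent Gaussian edges between them. Then \eqref{eq:symmetry} gives \eqref{eq:VD}.

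Finally, let $h$ be the largest $h_i$ below $\exp\sqrt{\log|x|}$. Then $\log\log h \geq c\log\log|x|$, and the proposition follows from \eqref{eq:D} and \eqref{eq:VD}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:approach}]
For fixed $h$, $D(h)$ is continuous in $\beta$ and decreasing in $K$. So the second claim follows from \eqref{eq:VD} and \eqref{eq:D}.

For the first one, integrate out the bulk in a finite volume. This gives the effective action $\mathcal S'(\phi) = \frac K2|\nabla\phi|^2 - \log Z(\phi)$, in which $\phi$ appears as a twist of the $\beta_1$-edges. Let $\del_F$ be the derivative in the direction of a function $F$. Lemma~\ref{lem:Ginibre}(b) gives $-\del_F^2\log Z(\phi) \leq \Pi(F)$ for all $\phi$. By \eqref{eq:ground} and exponential decay, $\Pi(F) \leq C_\beta|\nabla F|^2$ for $\beta<\beta_c$, uniformly in the volume. Integrating by parts twice,
\[
 (F_0-F_x)^2 = \av{(\phi_0-\phi_x)\,\del_F\mathcal S'}^2 \leq \av{(\phi_0-\phi_x)^2}\,\av{\del_F^2\mathcal S'},
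\]
and the last factor is at most $(K+C_\beta)|\nabla F|^2$. For $F_y = \min\{\log(1+|y|),\log(1+|x|)\}$ we obtain $V(x) \geq c_\beta\log|x|$.
\end{proof}

\section{Relation to the extraordinary-log scenario}
\label{sec:relation}

According to \cite{Metlitski}, the critical bulk adds a fixed amount of stiffness at every doubling of the scale. The stiffness at distance $|x|$ should thus be of order $\log|x|$. Lemma~\ref{lem:step} has the same form, since up to the error term it increases $1/D$ by a constant. However, one step takes us from $h$ to a power of $h$, because the polynomial loss \eqref{eq:leg} in the legs has to be made up for. This is the reason why we only obtain the lower bound $c\log\log|x|$ on the stiffness.

Our argument gives no upper bound on the stiffness at $\beta_c$. In particular, it does not exclude true long-range order on the surface.

By Lemma~\ref{lem:Ginibre}(a), Proposition~\ref{prop:critical} persists if further ferromagnetic couplings are added. It thus holds in the limit $\beta_1 \to \infty$, and for a Gaussian layer coupled to a plane in $\Z^3$, which is a vortex-free version of the defect considered in \cite{KrishnanMetlitski}.

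The Gaussian boundary layer enters through the real-valued flows \eqref{eq:flow}, which spread a unit of current over many cells. On an XY surface the currents are integers, and this weakening is not available. Surface vortices are expected to be irrelevant at large $K$, but our proof does not cover them.

\section{Conclusion}

For the three-dimensional XY model with a stiff Gaussian boundary layer, we proved that the surface stiffness is finite for $\beta<\beta_c$, diverges as $\beta\uparrow\beta_c$, and is infinite at $\beta_c$. Power-law decay of the surface correlations therefore does not survive at the bulk critical point, and the bound \eqref{eq:main} holds instead.

To go further, one would like to attach successive pieces of bulk at scales with a bounded ratio. This seems to require gluing estimates for the critical model that lose only constant factors. It would also be interesting to combine our construction with the vortex expansion of \cite{FS}, in order to reach the nearest-neighbor XY surface.

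\end{document}
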